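\documentclass[a4paper]{amsart}
\usepackage{amssymb}

\newtheorem*{theorem}{Theorem}
\newtheorem*{lemma}{Lemma}
\newtheorem*{proposition}{Proposition}
\newtheorem*{corollary}{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\Ga}{\mathbf{G}_a}
\newcommand{\ten}{\otimes}
\newcommand{\iso}{\xrightarrow{\sim}}
\newcommand{\opname}[1]{\operatorname{\mathsf{#1}}}
\newcommand{\Ext}{\opname{Ext}}
\newcommand{\End}{\opname{End}}
\newcommand{\RHom}{\opname{RHom}}
\newcommand{\Fun}{\opname{Fun}}
\newcommand{\per}{\opname{per}}
\newcommand{\Spl}{\opname{Spl}}
\newcommand{\Lie}{\opname{Lie}}
\newcommand{\Tr}{\opname{Tr}}
\newcommand{\dpic}{\opname{DPic}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\ca}{\mathcal{A}}
\newcommand{\cb}{\mathcal{B}}
\newcommand{\cc}{\mathcal{C}}
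\newcommand{\cd}{\mathcal{D}}
\newcommand{\ce}{\mathcal{E}}
\newcommand{\cf}{\mathcal{F}}
\newcommand{\ch}{\mathcal{H}}
\newcommand{\cm}{\mathcal{M}}
\newcommand{\co}{\mathcal{O}}
\newcommand{\cv}{\mathcal{V}}
\newcommand{\Hdg}{\mathsf{H}}
\renewcommand{\phi}{\varphi}

\begin{document}

\title{Calabi--Yau categories and abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the identity component of the derived Picard group of a
connected geometric Calabi--Yau category is an abelian variety with a
nondegenerate commutator pairing. We deduce a characterization of twisted
abelian varieties, a derived Torelli theorem for their noncommutative
analogues, and the classification of such categories in dimension one when
$HH_0\neq 0$.
\end{abstract}

\maketitle

\section{Introduction}

A smooth projective complex variety of dimension $n$ with trivial canonical
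bundle has at most $n$ independent holomorphic $1$-forms, and the bound is
reached exactly by the abelian varieties \cite{Beauville83}. These, in turn,
have been classified up to derived equivalence by Orlov \cite{Orlov02} and
Polishchuk \cite{Polishchuk96}. Now many Calabi--Yau categories occur as
admissible subcategories of derived categories of varieties without being
derived categories of varieties themselves \cite{Kuznetsov19}, \cite{Perry22}.
One would like to know which of them are abelian varieties and how to tell
these apart. To the best of our knowledge, the problem has been open even in
dimension one, where the expected answer is `the elliptic curves'. The results
we know of in this dimension start from additional structure: van Roosmalen
\cite{vanRoosmalen08} treats the derived categories of abelian categories, and
B.~Sung has reconstructed curves from categories with a stability condition.
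We will assume neither a $t$-structure nor the existence of point-like objects.
We show that a connected geometric Calabi--Yau category of dimension $n$
satisfies $\dim HH^1\leq 2n$. In the case of equality, we prove that the category
is determined by an abelian variety with a quadratic form on its first homology,
and we decide when it is a twisted abelian variety. In dimension one, it follows
that the category comes from an elliptic curve if and only if $HH_0\neq 0$.
Here we fall short of a complete classification: we cannot exclude the
existence of a one-dimensional example with $HH_0=0$.

Our starting point is Keller's idea \cite{Keller04} that Hochschild cohomology
is the Lie algebra of the derived Picard group, the bracket being obtained from
commutators of families of invertible bimodules. For a geometric Calabi--Yau
category, the identity component of this group turns out to be an abelian
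variety, so that infinitesimal commutators carry no information in degree one.
We therefore form the commutator of the universal family over the whole group.
It is a line bundle. We show that it is nondegenerate and use it to construct
the points of the variety we are looking for.

Several ingredients have well-known commutative models. The identity component
was computed for varieties by Rouquier \cite{Rouquier11}. It was used to
constrain derived equivalences by Popa--Schnell \cite{PopaSchnell11} and
Huybrechts--Nieper-Wisskirchen \cite{HNW11}, and in the enumerative theory of
Calabi--Yau categories by Hotchkiss--Perry \cite{HotchkissPerry24}. The
argument of \ref{NoAffine} is a categorical form of the fact that vector fields
with zeros act trivially on Hodge cohomology \cite{CarrellLieberman73}. For
abelian varieties, the Clifford action of \ref{Clifford} appears in
\cite{GLO01}, and the use of biextensions and Lagrangian subvarieties is due to
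Polishchuk \cite{Polishchuk96}. Noncommutative deformations of abelian surfaces
have been studied by Bayer, Perry, Pertusi and Zhao.

\section{Reminder on Calabi--Yau categories}

\subsection{Categories and families}\label{Families}
We work over $\C$, and all functors are derived. By a {\em category}, we mean a
nonzero smooth and proper dg category which is pretriangulated and idempotent
complete. Such a category has the Krull--Schmidt property. The dg functors
between two categories $\cc$ and $\cc'$ form a category
\[
\Fun(\cc,\cc')=\cc^{op}\ten\cc',
\]
and each of them has a left and a right adjoint \cite{Toen07},
\cite{ToenVaquie07}. We put $\ce=\Fun(\cc,\cc)$ and write $\Delta\in\ce$ for the
identity functor. The objects of $\ce$ are also called {\em kernels}.

For a variety $T$, a {\em family} over $T$ is an object of
$\cc_T=\cc\ten\per(T)$. By gluing such objects \'etale locally, one obtains the
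families twisted by a class $\alpha\in H^2(T,\Gm)$. Two twisted families $E$ and
$F$ yield a twisted perfect complex $\sHom(E,F)$ on $T$. Its formation commutes
with base change, so that its fibre at $t$ is $\RHom(E_t,F_t)$. Families of
kernels can be composed with each other and applied to families of objects.

\subsection{Hochschild cohomology and homology}\label{Hochschild}
We have $HH^j(\cc)=\Ext^j_\ce(\Delta,\Delta)$. The category $\cc$ is
{\em connected} if $HH^j(\cc)=0$ for $j<0$ and $HH^0(\cc)=\C$. It is
{\em Calabi--Yau of dimension $n$} if its Serre functor is isomorphic to
$\Delta[n]$ in $\ce$. Suppose that $\cc$ has both properties. We will use the
following facts, for which we refer to \cite{Kuznetsov19} and \cite{Perry22}.
\begin{itemize}
\item[(1)] If $\cc'$ is connected and Calabi--Yau of dimension $n'$, then
$\Fun(\cc,\cc')$ is connected and Calabi--Yau of dimension $n+n'$. Its Hochschild
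cohomology is $HH^*(\cc)\ten HH^*(\cc')$.
\item[(2)] By Serre duality in $\ce$, the cup product
\[
HH^j(\cc)\times HH^{2n-j}(\cc)\to HH^{2n}(\cc)\cong\C
\]
is a perfect pairing.
\item[(3)] There is a class $\sigma\in HH_n(\cc)$ such that the cap product with
$\sigma$ is an isomorphism $HH^j(\cc)\iso HH_{n-j}(\cc)$ for all $j$.
\item[(4)] The only nonzero admissible subcategory of $\cc$ is $\cc$. Indeed, a
semiorthogonal decomposition is orthogonal by Serre duality and thus yields an
idempotent of $HH^0(\cc)$.
\end{itemize}

\subsection{Geometric categories}\label{Geometric}
The category $\cc$ is {\em geometric} if it is an admissible subcategory of
$\cd^b(X)$ for a smooth projective variety $X$. In this case, the projection onto
$\cc$ is given by an object of $\cd^b(X\times X)$, which we identify with
$\Delta$. The category $\ce_T$ then consists of the perfect complexes $F$ on
$T\times X\times X$ such that $\Delta\circ F\circ\Delta\cong F$
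\cite{Kuznetsov11}.

The Hochschild--Kostant--Rosenberg isomorphism, multiplied by the square root of
the Todd class, identifies $HH_i(X)$ with $\bigoplus_{p-q=i}H^{p,q}(X)$. It takes
the map induced by an integral functor on Hochschild homology to the
cohomological Fourier--Mukai transform \cite[Theorem 1.2]{MacriStellari09}. Let
$\Hdg\subset H^*(X,\Q)$ be the image of the transform associated with $\Delta$.
We obtain a decomposition
\[
\Hdg\ten\C=\bigoplus_i \Hdg_i,\qquad \Hdg_i\cong HH_i(\cc),\qquad
\overline{\Hdg_i}=\Hdg_{-i}.
\]
The parity of $i$ is that of the cohomological degree.

\subsection{An example}\label{Example}
Let $A$ be an abelian variety of dimension $n$ and $\hat A$ its dual. The category
$\cd^b(A)$ is geometric, connected and Calabi--Yau of dimension $n$. The group
$A\times\hat A$ acts on it by translations and tensor products, and its Lie
algebra is
\[
H^0(A,T_A)\oplus H^1(A,\co_A)=HH^1(\cd^b(A)).
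\]
Translations and tensor products commute up to isomorphism, but in families they
only commute up to the Poincar\'e bundle. This endows $H_1(A\times\hat A,\Z)$ with
the hyperbolic quadratic form. By \cite{Orlov02} and \cite{Polishchuk96}, the
variety $A\times\hat A$ together with this form determines $\cd^b(A)$. One
recovers $A$ as the quotient by the isotropic subvariety $\hat A$, which is the
stabilizer of a skyscraper sheaf.

\subsection{A criterion for equivalence}\label{Criterion}
Let $M$ be a smooth projective variety of dimension $d$ and $U$ an
$\alpha$-twisted family over $M$ of objects of a category $\cd$. It defines a
functor
\[
\Phi_U:\cd^b(M,\alpha^{-1})\to\cd,\qquad \cf\mapsto \mathsf{R}\Gamma(M,U\ten\cf),
\]
which takes $\co_x$ to $U_x$. We have
\begin{equation}\label{Adjunction}
\RHom(E,\Phi_U\cf)=\mathsf{R}\Gamma(M,\sHom(E,U)\ten\cf),
\end{equation}
so that the left adjoint of $\Phi_U$ is $E\mapsto\sHom(E,U)^\vee$.

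\begin{lemma}
Suppose that $\cd$ is connected and Calabi--Yau, and that
$\sHom(U_x,U)\cong\co_x[-d]$ for each closed point $x$. Then $\Phi_U$ is an
equivalence.
\end{lemma}

\begin{proof}
The left adjoint takes $U_x$ to $\co_x$. The counit $\co_x\to\co_x$ is nonzero,
since it corresponds to the identity of $U_x\neq 0$. So it is invertible. Thus
$\Phi_U$ is fully faithful on the shifts of the $\co_x$. These form a spanning
class, and $\Phi_U$ is fully faithful by \cite[Theorem 2.3]{Bridgeland99}. Its
image is admissible, and we conclude by \ref{Hochschild}\,(4).
\end{proof}

\section{Reminder on the derived Picard group}\label{Picard}

Call an object $E$ {\em simple} if $\End(E)=\C$ and $\Ext^i(E,E)=0$ for $i<0$. By
\cite[Section 3]{ToenVaquie07}, the simple objects of a category $\cd$ form a
$\Gm$-gerbe over an algebraic space $\Spl(\cd)$ locally of finite type. Thus the
morphisms $T\to\Spl(\cd)$ are given by the twisted families of simple objects. Two
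families give the same morphism if and only if they differ by a twisted line
bundle, which is then unique up to isomorphism.

If $\cc$ is connected, the invertible kernels are simple. By [loc.\ cit.], they
form an open subspace of $\Spl(\ce)$, and this subspace is a group scheme locally
of finite type, the {\em derived Picard group} $\dpic(\cc)$. We denote its identity
component by $G$. This is a smooth connected algebraic group. It carries a
universal family of kernels $K$, twisted by a class $\alpha\in H^2(G,\Gm)$.

Let $F$ be a family of kernels over a smooth variety $T$, with $F_t=\Delta$. A
tangent vector $v\in\Ext^1(\co_t,\co_t)$ defines a natural transformation
$\eta_v:\pi\to\pi[1]$, where $\pi$ is the functor taking a family to its fibre at
$t$. The value of $\eta_v$ at $F$ is the {\em Kodaira--Spencer class}
$\kappa_F(v)\in HH^1(\cc)$. The following is the part in degree one of Keller's
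theorem \cite[Sections 4 and 5]{Keller04}, which classifies the first order
deformations of the bimodule $\Delta$.

\begin{theorem}
The map $\kappa_K:\Lie(G)\to HH^1(\cc)$ is an isomorphism.
\end{theorem}

We use it to identify the two spaces.

\section{The derived Picard group of a Calabi--Yau category}\label{MainResult}

Let $\cc$ be a connected Calabi--Yau category of dimension $n$. We put
\[
m=\dim HH^1(\cc)=\dim G.
\]
Suppose for the moment that $G$ is an abelian variety. We write it additively. Let
$K_1$ and $K_2$ be the inverse images of $K$ under the two projections of
$G\times G$. The families $K_1\circ K_2$ and $K_2\circ K_1$ have the same twist and
define the same morphism to $G$. So there is an untwisted line bundle $\cb$ on
$G\times G$ such that
\begin{equation}\label{Commutator}
K_1\circ K_2\cong (K_2\circ K_1)\ten\cb .
\end{equation}
It is trivial on $0\times G$ and on $G\times 0$, and the exchange of the factors
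takes it to its inverse. Therefore $c_1(\cb)$ lies in $H^1(G,\Z)\ten H^1(G,\Z)$ and
defines a symmetric bilinear form $b$ on $H_1(G,\Z)$. We call $b$ the
{\em commutator pairing}. An abelian subvariety $H\subset G$ is {\em Lagrangian} if
it is of dimension $m/2$ and $b$ vanishes on $H_1(H,\Z)$.

We say that $\cc$ is {\em nondegenerate} if $G$ is an abelian variety and $b$ is
nondegenerate over $\Q$. We say that $\cc$ is a {\em noncommutative abelian variety}
if it is nondegenerate and $m=2n$.

\begin{theorem}
Let $\cc$ be a connected Calabi--Yau category of dimension $n$.
\begin{itemize}
\item[a)] If $\cc$ is geometric, it is nondegenerate.
\item[b)] If $\cc$ is nondegenerate, then $HH^*(\cc)$ is a free graded module over
the exterior algebra on $HH^1(\cc)$. We have $m\leq 2n$ and $m\neq 2n-1$.
\item[c)] If $\cc$ is nondegenerate, we have $m=2n$ if and only if
\[
\Phi_K:\cd^b(G,\alpha^{-1})\to\cc^{op}\ten\cc
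\]
is an equivalence.
\item[d)] A noncommutative abelian variety is equivalent to the twisted derived
category of an abelian variety if and only if $G$ contains a Lagrangian subvariety.
If $H$ is such a subvariety, then $\cc\cong\cd^b(G/H,\alpha')$ for some Brauer class
$\alpha'$.
\item[e)] Two noncommutative abelian varieties $\cc$ and $\cc'$ are equivalent if
and only if there is an isomorphism of abelian varieties $G\iso G'$ preserving the
commutator pairings. Each such isomorphism is induced by an equivalence. If
$U(G,b)$ denotes the group of automorphisms of $G$ preserving $b$, we have an exact
sequence
\[
1\to \Z\times G(\C)\to\dpic(\cc)(\C)\to U(G,b)\to 1,
\]
where $\Z$ is generated by the shift.
\end{itemize}
\end{theorem}

Thus, among the connected geometric Calabi--Yau categories, the noncommutative
abelian varieties are singled out by the dimension of $HH^1$ alone. For derived
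categories of abelian varieties, part e) is the theorem of Orlov and Polishchuk.
The geometric hypothesis enters the theorem only through a), and we do not know
whether it can be removed there.

\begin{corollary}
Let $\cc$ be a connected geometric Calabi--Yau category of dimension $n$.
\begin{itemize}
\item[a)] Let $n=1$. Then $\cc$ is equivalent to the derived category of an elliptic
curve if and only if $HH_0(\cc)\neq 0$. This holds as soon as the Euler form of $\cc$
is not identically zero.
\item[b)] Let $n=2$ and $HH^1(\cc)\neq 0$. Then either $\cc$ is a noncommutative
abelian variety, or the Poincar\'e polynomial of $HH^*(\cc)$ is $(1+t)^2(1+t^2)$ or
$(1+t)(1+t^3)$.
\end{itemize}
\end{corollary}

In dimension one, the case left open is that of the Poincar\'e polynomial $1+t^2$.
We know of no example with this polynomial, nor with either of the two exceptional
polynomials in b). The proofs of the theorem and the corollary occupy the next
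section.

\section{Proof of the main theorem}

\subsection{Outline of the proof}\label{Outline}
We first show that the cap product with a Kodaira--Spencer class can be read off
from the action of the family on Hochschild homology (\ref{CapProduct}). In the
geometric case, this forces the affine subgroups of $G$ to act trivially, which the
Calabi--Yau property forbids (\ref{NoAffine}). In cohomology, the relation
(\ref{Commutator}) becomes a Clifford relation, and Hodge symmetry shows that the
corresponding form is nondegenerate (\ref{Clifford}).

The rest of the argument is about complexes on $G$. A complex which is unchanged
under tensoring with $\cb$ has small support (\ref{Support}). We apply this to the
morphisms between the kernels $K_g$ and obtain b) and c) in \ref{Kernels}. We then
average an arbitrary object over a Lagrangian subvariety (\ref{Invariant}) and show
that the indecomposable summands of the result behave like points (\ref{Points}).
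This gives d). For e), we carry out the same construction in $\Fun(\cc,\cc')$, the
Lagrangian subvariety being the graph of the given isomorphism (\ref{Torelli}).

\subsection{Cap products and families}\label{CapProduct}
Let $T$ be a smooth projective variety and $v$ a tangent vector at $t\in T$. Let
$\lambda_v:HH_*(T)\to\C$ be the linear form which takes a class to the value at $v$
of its component in $H^0(T,\Omega^1)$. A family of kernels $F\in\ce_T$ is a functor
$\cc\to\cc_T$. By the K\"unneth formula, it induces a map
\[
F_*:HH_*(\cc)\to HH_*(T)\ten HH_*(\cc).
\]

\begin{lemma}
If $F_t=\Delta$, then for $x\in HH_i(\cc)$ we have
\[
\kappa_F(v)\cap x=\pm(\lambda_v\ten 1)F_*(x),
\]
where the sign only depends on $i$.
\end{lemma}

\begin{proof}
Let $\Psi:\ca\to\ca'$ be a dg functor. An element $\eta$ of $\Ext^1(\Psi,\Psi)$ is a
Hochschild cohomology class of $\ca$ with coefficients in the bimodule
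$\ca'(\Psi?,\Psi-)$. The cap product with $\eta$, followed by the canonical map to
$HH_*(\ca')$, is a map
\[
[\eta]:HH_i(\ca)\to HH_{i-1}(\ca').
\]
By the naturality of the cap product, we have $[\eta\,\Theta]=[\eta]\circ\Theta_*$
for each dg functor $\Theta$ with target $\ca$. We take for $\Psi$ the fibre functor
$\pi:\cc_T\to\cc$ and for $\Theta$ the functor $F$. We find that the cap product
with $\kappa_F(v)$ equals $[\eta_v]\circ F_*$.

Now $\eta_v$ is the tensor product of the identity of $\cc$ with the corresponding
transformation of the fibre functor of $\per(T)$. Hence $[\eta_v]=\pm\lambda\ten 1$
for a linear form $\lambda$ on $HH_1(T)$. This form factors through the restriction
to an affine neighbourhood $\operatorname{Spec}S$ of $t$. There, $\eta_v$ is
represented by the derivation $v:S\to\C$, so that $\lambda$ takes the Hochschild
chain $s_0\ten s_1$ to $\pm s_0(t)v(s_1)$. Thus $\lambda=\pm\lambda_v$.
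\end{proof}

\subsection{Absence of affine subgroups}\label{NoAffine}
In this paragraph and the next, $\cc\subset\cd^b(X)$ is geometric, connected and
Calabi--Yau of dimension $n$.

\begin{proposition}
The group $G$ is an abelian variety.
\end{proposition}

\begin{proof}
Otherwise, by Chevalley's theorem, $G$ has a nontrivial connected affine subgroup,
hence a closed subgroup $T$ isomorphic to $\Ga$ or $\Gm$. Since $H^2(T,\Gm)$
vanishes, the inclusion of $T$ is given by an untwisted family of kernels. We view
this family as a bounded complex of coherent sheaves on $T\times X\times X$ and
extend it to an object $F'$ of $\cd^b(\PP^1\times X\times X)$. Then
$F=\Delta\circ F'\circ\Delta$ is a family of kernels over $\PP^1$ which extends the
given one.

Let $v\neq 0$ be a tangent vector of $T$ at the origin. By section~\ref{Picard}, the
class $u=\kappa_F(v)$ is nonzero. Since $H^0(\PP^1,\Omega^1)=0$,
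lemma~\ref{CapProduct} shows that $u\cap\sigma=0$. This contradicts
\ref{Hochschild}\,(3).
\end{proof}

\subsection{The Clifford relations}\label{Clifford}
The class $\alpha$ is torsion because $G$ is smooth. If $N>0$ is such that
$\alpha^N=1$, then $\alpha$ comes from $H^2(G,\mu_N)$, on which the multiplication
by $N$ of $G$ acts by $N^2=0$. So the morphism $N:G\to G$ is given by an untwisted
family $\tilde K$. By (\ref{Commutator}), we have
\begin{equation}\label{CommutatorN}
\tilde K_1\circ\tilde K_2\cong(\tilde K_2\circ\tilde K_1)\ten\cb^{N^2}.
\end{equation}

The cohomological transform of $\tilde K$ relative to $G$ is an $H^*(G,\Q)$-linear
endomorphism of $H^*(G,\Q)\ten\Hdg$. We regard it as an even element
\[
\Gamma=\Gamma_0+\Gamma_1+\cdots,\qquad \Gamma_j\in H^j(G,\Q)\ten\End(\Hdg),
\]
of the super algebra $H^*(G,\Q)\ten\End(\Hdg)$. Since $\tilde K_0=\Delta$, we have
$\Gamma_0=1$. The component $\Gamma_1$ is a linear map $\gamma$ from $H_1(G,\Q)$ to
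the odd endomorphisms of $\Hdg$.

\begin{lemma}
For $x,y\in H_1(G,\Q)$, we have
$\gamma(x)\gamma(y)+\gamma(y)\gamma(x)=-N^2\,b(x,y)$.
\end{lemma}

\begin{proof}
By the Grothendieck--Riemann--Roch theorem, (\ref{CommutatorN}) yields
\[
p_1^*\Gamma\cdot p_2^*\Gamma=p_2^*\Gamma\cdot p_1^*\Gamma\cdot\exp(N^2c_1(\cb)).
\]
We take the component in $H^1(G)\ten H^1(G)\ten\End(\Hdg)$ and find
\[
p_1^*\Gamma_1\cdot p_2^*\Gamma_1-p_2^*\Gamma_1\cdot p_1^*\Gamma_1=N^2c_1(\cb).
\]
Write $\Gamma_1=\sum\xi_i\ten\gamma_i$ for a basis $\xi_i$ of $H^1(G,\Q)$. Since the
$\xi_i$ and the $\gamma_i$ are odd, the left hand side equals
$-\sum p_1^*\xi_i\;p_2^*\xi_j\ten(\gamma_i\gamma_j+\gamma_j\gamma_i)$.
\end{proof}

\begin{proposition}
The form $b$ is nondegenerate.
\end{proposition}

\begin{proof}
We have $H_1(G,\C)=V\oplus\overline V$, where $V=\Lie(G)=HH^1(\cc)$ is dual to
$H^{1,0}(G)$. Since $\Gamma$ is given by algebraic classes, it preserves the
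difference $p-q$ of the Hodge indices. So for $v\in V$, the operator $\gamma(v)$
maps $\Hdg_i$ to $\Hdg_{i-1}$, and its complex conjugate $\gamma(\bar v)$ maps
$\Hdg_i$ to $\Hdg_{i+1}$. In particular, the above lemma shows that $V$ and
$\overline V$ are isotropic.

By lemma~\ref{CapProduct}, the restriction of $\gamma(v)$ to $\Hdg_i$ is the cap
product with $v$, up to a nonzero factor which only depends on $i$. Hence
\ref{Hochschild}\,(2) and (3) give the following.
\begin{itemize}
\item[(i)] We have $\Hdg_{n+1}=0$ and $\Hdg_n=\C\sigma$, and the map
$v\mapsto\gamma(v)\sigma$ is a bijection from $V$ onto $\Hdg_{n-1}$.
\item[(ii)] The pairing $V\times\Hdg_{1-n}\to\Hdg_{-n}$ given by $\gamma$ is perfect.
\end{itemize}
The complex conjugate of (ii) says that the pairing
$\overline V\times\Hdg_{n-1}\to\Hdg_n$ is perfect. For $v,w\in V$, we have
$\gamma(\bar w)\sigma=0$ and therefore
\[
-N^2\,b(v,\bar w)\,\sigma=\gamma(\bar w)\gamma(v)\sigma .
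\]
It follows that $b$ is a perfect pairing between $V$ and $\overline V$.
\end{proof}

This completes the proof of part a) of the theorem.

\subsection{Complexes fixed by the commutator bundle}\label{Support}
From here to the end of \ref{Torelli}, $\cc$ is a nondegenerate connected
Calabi--Yau category of dimension $n$. It need not be geometric.

Let $H\subset G$ be an abelian subvariety of dimension $d$. The restriction of $\cb$
to $G\times H$ is the inverse image of the Poincar\'e bundle under $\beta_H\times 1$,
for a homomorphism $\beta_H:G\to\hat H$. Since $b$ is nondegenerate, $\beta_H$ is
surjective. Let $r\neq 0$ be an integer and let $i:Z\to G$ be the inclusion of the
kernel of $r\beta_H$. It is a smooth subgroup of codimension $d$.

\begin{lemma}
Let $\cm$ be a twisted perfect complex on $G$ such that
$p_1^*\cm\cong p_1^*\cm\ten\cb^r$ on $G\times H$. Then $\cm$ is a direct summand of
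$i_*i^*\cm[-d]$.
\end{lemma}

\begin{proof}
We apply $p_{1*}$. The left hand side becomes $\cm\ten H^*(H,\co_H)$, which has
$\cm$ as a direct summand. The direct image of the Poincar\'e bundle on $\hat H$ is
$\co_0[-d]$ \cite{Mukai81}. By flat base change along $r\beta_H$, we obtain
$p_{1*}\cb^r\cong\co_Z[-d]$. So the right hand side becomes $\cm\ten\co_Z[-d]$.
\end{proof}

\subsection{Morphisms between kernels}\label{Kernels}
Consider the complex $\ch=\sHom(\Delta,K)$ on $G$.

\begin{lemma}
The complex $\ch$ is a finite direct sum of shifts of sheaves $\co_s$, $s\in G$.
\end{lemma}

\begin{proof}
The conjugation by $K_2$ is an untwisted autoequivalence of the category of families
of kernels over $G\times G$. It fixes $\Delta$ and, by (\ref{Commutator}), takes
$K_1$ to $K_1\ten\cb^{-1}$. Thus $p_1^*\ch\cong p_1^*\ch\ten\cb^{-1}$. We apply
lemma~\ref{Support} with $H=G$. The group $Z$ is finite and reduced, so that
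$i_*i^*\ch$ is of the required form. By the Krull--Schmidt property, so are its
direct summands.
\end{proof}

By (\ref{Adjunction}), we have $\Ext^*(\Delta,K_s)=H^*(G,\ch\ten\co_s)$. This
identification is compatible with the action of the algebra
$\Ext^*(\co_s,\co_s)=\Lambda\,T_sG$, which acts on the left hand side through
$\Phi_K$. The Koszul resolution shows that $H^*(G,\co_s\ten\co_s)$ is free of rank one
over this algebra. By the lemma, we conclude that
\begin{equation}\label{Free}
\Ext^*(\Delta,K_s)\text{ is a free graded module over }\Lambda\,T_sG .
\end{equation}

\begin{proof}[Proof of part b) of the theorem]
For $s=0$, the space $T_0G=HH^1(\cc)$ acts by the cup product, so (\ref{Free}) is the
first assertion. It follows that the Poincar\'e polynomial of $HH^*(\cc)$ is of the
form
\begin{equation}\label{Poincare}
(1+t)^m R(t),
\end{equation}
where $R$ has constant term $1$ and no linear term. By \ref{Hochschild}\,(2), the
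polynomial $R$ is palindromic of degree $2n-m$. So this degree is nonnegative and
different from $1$.
\end{proof}

\begin{proposition}
If $m=2n$, then $\ch\cong\co_0[-2n]$.
\end{proposition}

\begin{proof}
Let $s$ be in the support of $\ch$ and let $\theta\in\Ext^{2n}(K_s,K_s)$ be the image
of a generator of $\Lambda^{2n}T_sG$. By (\ref{Free}), there is a morphism
$f:\Delta\to K_s[j]$ with $\theta f\neq 0$. By Serre duality in $\ce$, there is a
morphism $f':K_s[j]\to\Delta$ such that
\[
\Tr(\theta ff')=\pm\Tr(f'\theta f)\neq 0.
\]
Thus $ff'$ is a nonzero endomorphism of the simple object $K_s[j]$. So this object is
a direct summand of $\Delta$, and $K_s\cong\Delta[-j]$. It follows that
$K_{ls}\cong\Delta[-lj]$ for all $l\in\Z$. The fibres of the perfect complex $\ch$
have their homology in a fixed finite range of degrees, so $j=0$ and $s=0$.

By the lemma, $\ch$ is a sum of shifts of $\co_0$. A summand $\co_0[-j]$ contributes
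to the fibre at $0$ in the degrees from $j-2n$ to $j$. This fibre is $HH^*(\cc)$,
which lies in the degrees from $0$ to $2n$ and is one-dimensional in degree $0$. So
there is only one summand, and $j=2n$.
\end{proof}

\begin{proof}[Proof of part c) of the theorem]
Suppose that $m=2n$. After composing with $K_{-g}$, the proposition gives
$\sHom(K_g,K)\cong\co_g[-2n]$ for each $g\in G$. By lemma~\ref{Criterion}, the functor
$\Phi_K$ is an equivalence. The converse follows by comparing the Serre functors.
\end{proof}

Note that for $m=2n$, the inverse of $\Phi_K$ is its left adjoint. Hence
\begin{equation}\label{Duality}
F\mapsto\sHom(F,K)\text{ is an anti-equivalence from }\ce\text{ to }\cd^b(G,\alpha).
\end{equation}

\subsection{Invariant objects}\label{Invariant}
Let $H\subset G$ be an abelian subvariety such that $b$ vanishes on $H_1(H,\Z)$. Then
$\cb$ is trivial on $H\times H$. Let $\mu$ denote the addition of $H$.

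\begin{lemma}
There are an integer $N>0$, an untwisted family of kernels $K'$ over $H$ defining the
morphism $h\mapsto Nh$, and an indecomposable object $P$ of $\cc$ such that
$K'(P)\cong P\ten\co_H$.
\end{lemma}

\begin{proof}
As in \ref{Clifford}, we find an untwisted family $K'$ defining $h\mapsto Nh$ for some
$N$. On $H\times H$, we have
\[
K'_1\circ K'_2\cong\mu^*K'\ten\Lambda
\]
for a line bundle $\Lambda$ which is trivial on both axes and hence biadditive. Since
$\cb$ is trivial on $H\times H$, the bundle $\Lambda$ is symmetric. So if $L$ is its
restriction to the diagonal, we have
\[
\Lambda^2\cong\mu^*L\ten p_1^*L^{-1}\ten p_2^*L^{-1}.
\]
Pulling $K'$ back along the multiplication by $2$ replaces $N$ with $2N$ and $\Lambda$
with $\Lambda^4$. If we then tensor with $L^2$, we obtain a new family, which we again
denote by $K'$, such that
\begin{equation}\label{Multiplicative}
K'_1\circ K'_2\cong\mu^*K'.
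\end{equation}
This relation remains true if we tensor $K'$ with a line bundle $\xi\in\hat H$.

Choose an object $E\neq 0$. The Fourier--Mukai transform of the family $K'(E)$ is a
nonzero family over $\hat H$. So it has a nonzero fibre at some point $\xi$. After
replacing $K'$ with $K'\ten\xi$, we may assume that the object
\[
Q=\mathsf{R}\Gamma(H,K'(E))
\]
of $\cc$ is nonzero. By (\ref{Multiplicative}) and base change, we have
\[
K'(Q)\cong p_{1*}\mu^*K'(E)\cong Q\ten\co_H .
\]

Let $P$ be an indecomposable summand of $Q$. Then $K'(P)$ is a summand of $Q\ten\co_H$.
For each indecomposable $P'$ in $\cc$, the algebra
\[
\End(P'\ten\co_H)=\bigoplus_{j\geq 0}\Ext^{-j}(P',P')\ten H^j(H,\co_H)
\]
is local, because the terms with $j>0$ form a nilpotent ideal. By the Krull--Schmidt
property of $\cc_H$, we have $K'(P)\cong P''\ten\co_H$ for some object $P''$. The fibre
at $0$ shows that $P''\cong P$.
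\end{proof}

\subsection{Point objects}\label{Points}
Suppose that $m=2n$ and that $H$ is Lagrangian. Let $N$, $K'$ and $P$ be as in
lemma~\ref{Invariant}. We consider the twisted complex
\[
\cm=\sHom(P,K(P))
\]
on $G$. Its fibre at $0$ is $\RHom(P,P)$.

\begin{proposition}
The object $P$ is simple, and $\cm\cong\cv[-n]$ for a twisted line bundle $\cv$ on $H$,
extended by zero to $G$.
\end{proposition}

\begin{proof}
{\em Step 1: the complex $\cm$ is indecomposable.} Let $F\in\ce$ be the functor
$\RHom(P,?)\ten P$. It is the composition $\iota\circ\iota^R$, where
$\iota:\per(\C)\to\cc$ is given by $P$ and $\iota^R$ is its right adjoint. By
adjunction, $\sHom(F,K)\cong\cm$. So (\ref{Duality}) and the K\"unneth formula give
\begin{equation}\label{EndM}
\Ext^*(\cm,\cm)\cong\Ext^*(P,P)\ten\Ext^*(P,P)^{op}.
\end{equation}
A finite-dimensional $\Z$-graded algebra is local if and only if its component of
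degree $0$ is, and a tensor product of finite-dimensional local $\C$-algebras is
local. Since $P$ is indecomposable, $\End(\cm)$ is local.

{\em Step 2: the complex $\cm$ is a shifted vector bundle on $H$.} We apply the
autoequivalence $K'_2$ to the families over $G\times H$. Using (\ref{Commutator}) and
$K'(P)\cong P\ten\co_H$, we find
\[
p_1^*\cm\cong\sHom(K'_2P,\,K'_2K_1P)\cong\sHom(P,\,K_1K'_2P)\ten\cb^{-N}
\cong p_1^*\cm\ten\cb^{-N}.
\]
By lemma~\ref{Support}, $\cm$ is a direct summand of $i_*i^*\cm[-n]$, where $Z$ is the
kernel of $N\beta_H$. This smooth group has dimension $n$ and contains $H$. So it is a
finite disjoint union of cosets $g+H$.

For such a coset, let $\nu:H\to g+H$ be the finite \'etale map $h\mapsto g+Nh$. The
families $\nu^*K$ and $K_g\circ K'$ differ by a twisted line bundle $L$ on $H$. Hence
\begin{equation}\label{Constant}
\nu^*\cm\cong\RHom(P,K_gP)\ten L .
\end{equation}
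As we are in characteristic $0$, the restriction of $\cm$ to $g+H$ is a direct summand
of $\nu_*\nu^*\cm$, which is a sum of shifts of the twisted vector bundle $\nu_*L$. By
Step 1 and the Krull--Schmidt property, it follows that $\cm\cong\cv[-j]$, where $\cv$
is a twisted vector bundle on a single coset. This coset is $H$, because the fibre of
$\cm$ at $0$ does not vanish.

{\em Step 3: the shift and the rank.} Let $r$ be the rank of $\cv$. Since $H$ is of
codimension $n$ in $G$, the graded space $\Ext^*(P,P)$ is nonzero exactly in the degrees
from $j-n$ to $j$, and it is of dimension $r$ in both extreme degrees. Serre duality
exchanges the degrees $l$ and $n-l$, so $j=n$. Thus $P$ has no negative self-extensions
and $\End(P)$ is of dimension $r$. By (\ref{EndM}), the algebra $\End(\cv)=\End(\cm)$ is
of dimension $r^2$. On the other hand, by taking the top homology sheaf in
(\ref{Constant}) for $g=0$, we see that the inverse image of the bundle $\cv$ under
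$\nu$ is $L^{\oplus r}$. So $\End(\cv)$ embeds into $M_r(\C)$ and must be equal to it.
Since $\End(\cv)$ is local, we have $r=1$.
\end{proof}

\begin{proof}[Proof of part d) of the theorem]
Let $H$ be Lagrangian. Since $P$ is simple, the family $K(P)$ defines a morphism
$G\to\Spl(\cc)$. On $G\times H$, the families
\[
K_{g+Nh}(P)\qquad\text{and}\qquad K_gK'_h(P)\cong K_g(P)
\]
differ by a twisted line bundle. As the multiplication by $N$ is an \'etale covering of
$H$, our morphism is $H$-invariant and factors through $A=G/H$. Let $U$ be the
corresponding twisted family over $A$. The inverse image of $\sHom(U_0,U)$ under the
smooth surjection $G\to A$ is locally isomorphic to $\cm$. By the proposition, we have
$\sHom(U_0,U)\cong\co_0[-n]$. By applying the autoequivalences $K_g$, we obtain
$\sHom(U_x,U)\cong\co_x[-n]$ for all $x\in A$. Lemma~\ref{Criterion} shows that $\Phi_U$
is an equivalence from a twisted derived category of $A$ to $\cc$.

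Conversely, suppose that $\cc\cong\cd^b(A,\alpha')$ for an abelian variety $A$. The Serre
functor shows that $\dim A=n$. The tensor product with the Poincar\'e bundle defines an
injective homomorphism $\hat A\to G$. Since tensor products with line bundles commute in
families, $\cb$ is trivial on $\hat A\times\hat A$. Thus $\hat A$ is Lagrangian.
\end{proof}

\subsection{The Torelli theorem}\label{Torelli}
We prove part e). Let $\cc$ and $\cc'$ be noncommutative abelian varieties. In this
paragraph, primes indicate the objects associated with $\cc'$. An equivalence
$\cc\to\cc'$ induces, by conjugation, an isomorphism $G\to G'$ which preserves the
relation (\ref{Commutator}) and hence the commutator pairing.

Conversely, let $\phi:G\to G'$ be an isomorphism preserving the pairings. Then $n'=n$.
The category $\cd=\Fun(\cc,\cc')$ is connected and Calabi--Yau of dimension $2n$, and
$HH^1(\cd)$ is of dimension $4n$. Let $G_\cd$ be the identity component of its derived
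Picard group. The formula
\[
(g,g')\cdot F=K'_{g'}\circ F\circ K_{-g}
\]
defines a homomorphism $G\times G'\to G_\cd$. If $(g,g')$ is in its kernel, the K\"unneth
formula shows that $\Ext^*(\Delta,K_{-g})$ and $\Ext^*(\Delta',K'_{g'})$ are nonzero. By
proposition~\ref{Kernels}, we then have $g=0$ and $g'=0$. For reasons of dimension, the
homomorphism is therefore an isomorphism.

The left and right actions commute with each other, and the right action reverses the
order of composition. So the commutator pairing of $\cd$ is $(-b)\oplus b'$. Thus $\cd$
is a noncommutative abelian variety, and the graph of $\phi$ is Lagrangian in $G_\cd$.
Proposition~\ref{Points} provides a functor $P:\cc\to\cc'$ such that
\begin{equation}\label{Intertwine}
K'_{\phi(g)}\circ P\cong P\circ K_g\qquad\text{for all }g\in G,
\end{equation}
and such that the associated complex $\cm$ is a twisted line bundle on the graph of
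$\phi$, placed in degree $2n$. The graph meets $G\times 0$ transversally and only at the
origin. Let $P^L$ be the left adjoint of $P$. By restricting $\cm$ to $G\times 0$ and
changing $g$ into $-g$, we obtain
\[
\sHom(P^L\circ P,K)\cong\sHom(P,P\circ K)\cong\co_0[-2n]\cong\sHom(\Delta,K).
\]
By (\ref{Duality}), we have $P^L\circ P\cong\Delta$. The counit $P^L\circ P\to\Delta$ is
nonzero and $\Delta$ is simple, so the counit is invertible. Hence $P$ is fully faithful,
and it is an equivalence by \ref{Hochschild}\,(4). By (\ref{Intertwine}), it induces
$\phi$.

It remains to determine the kernel of the map $\dpic(\cc)(\C)\to U(G,b)$. It contains
$G(\C)$ and the shifts, and we have seen in the proof of proposition~\ref{Kernels} that no
nontrivial shift lies in $G$. Let $F$ be an invertible kernel which induces the identity
of $G$. The complex $\cm_F=\sHom(F,K)$ is nonzero by (\ref{Duality}). After composing $F$
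with some $K_g$, we may assume that its fibre at $0$ is nonzero. We have
$K\circ F\cong(F\circ K)\ten\xi$ for a line bundle $\xi$ on $G$. The conjugation by $K_2$
yields
\[
p_1^*\cm_F\cong p_1^*\cm_F\ten\cb^{-1}\ten p_2^*\xi^{-1}.
\]
By restricting to $0\times G$, we see that $\xi$ is trivial. Now lemma~\ref{Support},
applied with $H=G$, shows that $\cm_F$ is a sum of shifts of sheaves $\co_s$. Since $F$ is
simple, there is only one summand. By (\ref{Duality}) and proposition~\ref{Kernels}, the
kernel $F$ is a shift of some $K_s$. This ends the proof of the theorem. \qed

\subsection{Proof of the corollary}\label{ProofCorollary}
By part a) of the theorem, $\cc$ is nondegenerate. For $n=2$ and $m>0$, part b) of the
theorem leaves the values $m=4$, $2$ and $1$. In the last two cases, the polynomial $R$ in
(\ref{Poincare}) is palindromic of degree $2$, respectively $3$, and has no linear term.
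So it equals $1+t^2$, respectively $1+t^3$. This proves b).

Let $n=1$. For an elliptic curve, $HH_0$ is of dimension $2$. Conversely, suppose that
$HH_0(\cc)\neq 0$. Since $HH^1(\cc)\cong HH_0(\cc)$, part b) of the theorem gives $m=2$.
Thus $\cc$ is a noncommutative abelian variety and $G$ is an abelian surface. We construct
a Lagrangian curve in $G$.

In the notation of \ref{Geometric}, the spaces $\Hdg_{-1}$, $\Hdg_0$, $\Hdg_1$ have the
dimensions $1$, $2$, $1$, and the other $\Hdg_i$ vanish. So $\Hdg_0$ is the
complexification of the even part of $\Hdg$ and contains a rational vector $z\neq 0$. Let
$W$ be the kernel of the map
\[
H_1(G,\Q)\to\Hdg^{odd},\qquad x\mapsto\gamma(x)z .
\]
The source has dimension $4$ and the target dimension $2$, so $\dim W\geq 2$. The map takes
$V$ to $\Hdg_{-1}$ and $\overline V$ to $\Hdg_1$, so $W$ is a Hodge substructure. By
lemma~\ref{Clifford}, we have $b(x,y)z=0$ for all $x,y\in W$. Hence $W$ is isotropic, and
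it is of dimension $2$ because $b$ is nondegenerate. Therefore $W=H_1(H,\Q)$ for a
Lagrangian elliptic curve $H\subset G$. By part d) of the theorem, $\cc$ is a twisted
derived category of the elliptic curve $G/H$. The Brauer group of a complex curve
vanishes, so that
\[
\cc\cong\cd^b(G/H).
\]
Finally, the Euler form factors through the Chern character with values in $HH_0(\cc)$
\cite{Shklyarov13}. If it is not identically zero, then $HH_0(\cc)\neq 0$. \qed

\end{document}
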